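\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\title{The sharp computational threshold for the\\ antiferromagnetic Potts model in an external field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the $q$-state antiferromagnetic Potts model with edge parameter $p\in[0,1)$ and a field $\lambda>0$ on one color, on arbitrary graphs of maximum degree $\Delta\geqslant3$. Assuming $q-1\geqslant100(1-p)\Delta$, we prove that the threshold for approximate counting is exactly the uniqueness threshold of the $\Delta$-regular tree. Inside the uniqueness region there is strong spatial mixing on every graph, a deterministic approximation scheme, and optimal mixing of the Glauber dynamics. On its boundary the dynamics mixes in polynomial time, with the possible exception of one point. Outside it approximation is NP-hard. This appears to be the first exact result of this kind for a model that does not reduce to two spins. The proof shows that the effect of each cycle on the remaining colors is outweighed by the branches which that cycle removes from the recursion.
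\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:intro}

In this paper, we ask whether the phase transition of the antiferromagnetic (AF) Potts model on the regular tree is also the point at which approximate counting on bounded degree graphs becomes hard. For two spin values this is a theorem. For three or more it is a conjecture, and the known algorithms stop short of the tree threshold. We prove that the two thresholds coincide for the Potts model with a field on one color, at every temperature and every field strength, once the number of colors is a large enough multiple of the degree.

Fix integers $q,\Delta\geqslant3$, an edge parameter $p\in[0,1)$ and a field $\lambda>0$. Put $\lambda_1=\lambda$ and $\lambda_c=1$ for $2\leqslant c\leqslant q$. Let $G=(V,E)$ be a finite simple graph, and let $M(\sigma)$ count the monochromatic edges of $\sigma\in[q]^V$. The Potts measure and its partition function are
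\begin{equation}\label{eq:mu}
\mu_G[\sigma]=\frac1{Z_G}\,p^{M(\sigma)}\prod_{v\in V}\lambda_{\sigma_v},
\qquad
Z_G=\sum_{\sigma\in[q]^V}p^{M(\sigma)}\prod_{v\in V}\lambda_{\sigma_v}.
\end{equation}
With $0^0=1$, the case $p=0$ gives proper colorings weighted by the size of the first color class. Throughout, we write
\[
d=\Delta-1,\qquad N=q-1,\qquad \beta=1-p,\qquad \gamma=1-\frac{\beta}{N}.
\]

The candidate threshold comes from the $d$-ary tree. Suppose that every child of a vertex gives odds $R$ to color $1$ and treats the other colors equally. The odds at the parent are then
\[
F(R)=\frac{\lambda}{N}\left(\frac{pR+1}{R+\gamma}\right)^d.
\]
The decreasing function $F$ has one fixed point $R_*$, whose stability is governed by
\begin{equation}\label{eq:theta}
\theta:=|F'(R_*)|=\frac{d(1-p\gamma)R_*}{(pR_*+1)(R_*+\gamma)}.
\end{equation}
At zero field ($\lambda=1$) we have $R_*=1/N$, and $\theta\leqslant1$ reads $p\geqslant1-q/\Delta$. Wu, Xu and Yang~\cite{WXY} recently proved that this is the uniqueness threshold on the tree, completing a line of work that began with Jonasson~\cite{Jon}. They also record the folklore conjecture that the same threshold governs counting and sampling on all graphs of maximum degree $\Delta$.

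For AF two-spin systems the corresponding picture is known. Weitz~\cite{Wei} gave an algorithm for the hard-core model up to the tree threshold, and it was extended in~\cite{SST,LLY}. Hardness beyond the threshold is due to Sly~\cite{Sly10}, Sly and Sun~\cite{SS}, and Galanis, \v{S}tefankovi\v{c} and Vigoda~\cite{GSV16}. The Glauber dynamics mixes optimally below the threshold~\cite{CLV}, and in polynomial time at the threshold for the hard-core and Ising models~\cite{CCYZ}.

Hardness extends to many multi-spin systems~\cite{GSV15}, but the algorithms do not. Weitz's method identifies a marginal on a graph with a marginal on a tree, and there are obstructions to such a reduction for more than two spins~\cite{LMP}. Moreover, uniqueness on the tree need not imply uniqueness on other graphs~\cite{Sly08}. Recursions for multi-spin systems on general graphs were developed in~\cite{GK,LY,LSS}, and they lose a constant factor. For proper colorings at zero field, Li and Oveis Gharan~\cite{LO} and Yang~\cite{Yan} have reached $q\geqslant1.7408\Delta$ and $q\geqslant(1+1/e+\varepsilon)\Delta$ for large $\Delta$. Yang's proof is based on a hard-core model hidden in each color class. Results closer to the threshold assume large girth~\cite{CLMM}, or girth five and large degree~\cite{CL}, and still leave a gap. We know of no AF multi-spin system, apart from two-spin systems in disguise, for which an algorithm on all bounded degree graphs was known to reach the hardness threshold.

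\subsection{Main result}

We say that \emph{strong spatial mixing} holds if there are $K<\infty$ and $\Theta<1$ with the following property. For every graph $G$ of maximum degree at most $\Delta$, every vertex $v$, and any two feasible assignments $\tau,\tau'$ on the same set that agree within distance $r$ of $v$,
\[
\max_{a\in[q]}\bigl|\mu_G[\sigma_v=a\mid\tau]-\mu_G[\sigma_v=a\mid\tau']\bigr|\leqslant K\Theta^r .
\]
An FPTAS (respectively, FPRAS) is a deterministic (respectively, randomized) algorithm that approximates $Z_G$ to relative error $\varepsilon$ in time polynomial in $|V|$ and $1/\varepsilon$. The parameters $q,\Delta,p,\lambda$ are fixed, and $p,\lambda$ are efficiently computable in the algorithmic statements.

\begin{theorem}[Sharp computational threshold]\label{thm:main}
Let $q,\Delta\geqslant3$, $p\in[0,1)$ and $\lambda>0$, and assume that
\begin{equation}\label{eq:kappa}
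\kappa:=\frac{(1-p)\Delta}{q-1}\leqslant\frac1{100}.
\end{equation}
The model has a unique Gibbs measure on the infinite $\Delta$-regular tree if and only if $\theta\leqslant1$. On graphs of maximum degree at most $\Delta$, the following statements hold.
\begin{enumerate}
\item[(i)] If $\theta<1$, then strong spatial mixing holds, $Z_G$ has an FPTAS, and the Glauber dynamics mixes in $O(|V|\log|V|)$ steps.
\item[(ii)] If $\theta=1$ and $pR_*^2\neq\gamma$, then the Glauber dynamics mixes in polynomial time and $Z_G$ has an FPRAS.
\item[(iii)] If $\theta>1$, then $Z_G$ has no FPRAS unless $\mathrm{NP}=\mathrm{RP}$, even on triangle-free $\Delta$-regular graphs.
\end{enumerate}
\end{theorem}

If $q>100\Delta$, condition \eqref{eq:kappa} holds at every temperature, so the theorem covers the whole $(p,\lambda)$ phase diagram except for the point excluded in (ii). For $p>0$, the set of fields with $\theta>1$ is a bounded open interval, possibly empty. The excluded point is the one at which this interval closes up. At zero temperature there is no exception, and solving $\theta=1$ gives the following dichotomy.

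\begin{corollary}[Weighted colorings]\label{cor:colorings}
Let $\Delta\geqslant3$, $q>100\Delta$ and $p=0$. Unless $\mathrm{NP}=\mathrm{RP}$, there is an FPRAS for $Z_G$ on graphs of maximum degree at most $\Delta$ if and only if
\[
\lambda\leqslant(q-1)\left(\frac{q-2}{q-1}\right)^{\Delta}\frac{(\Delta-1)^{\Delta-1}}{(\Delta-2)^{\Delta}}.
\]
There is an FPTAS whenever the inequality is strict.
\end{corollary}

We do not prove the zero-field conjecture. Its threshold lies on the same critical surface $\{\theta=1\}$, but outside the range \eqref{eq:kappa}. At zero field, $q-1$ directions become unstable together, whereas our proof uses that only one does. We have not optimized the constant $100$. With this constant, a transition occurs in the range \eqref{eq:kappa} only when $q$ is at least a few hundred.

\subsection{Outline of the proof}

On a tree with free boundary, summing over the colors $2,\ldots,q$ leaves a two-spin system. On a graph with cycles it does not. For example, at $p=0$ the first color class $S$ has weight $\lambda^{|S|}$ times the number of $N$-colorings of $G-S$. A triangle has fewer than $N^3\gamma^3$ such colorings, so triangles \emph{increase} the effective field. A uniform bound on this increase, however small, gives an algorithm only at a positive distance from the threshold. To reach the threshold we must pay for the cycles exactly where they occur.

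In Section~\ref{sec:recursion} we delete a vertex and compare each of its possible colors with a \emph{blurred} value, which is the uniform mixture of the colors $2,\ldots,q$. The log-odds $\ell$ of color $1$ then satisfies
\[
\ell=s-\sum_{j=1}^dU(\ell_j)-\log W,
\]
where $s$ is a constant and $U$ is an increasing function. Without the last term this is the two-spin recursion. The factor $W$ contains everything that involves the other colors. It equals $1$ unless the recursion meets a cycle or a vertex whose color has been fixed.

Both events leave \emph{pins}, which are half-edges carrying a fixed value. Pins cause $W$ to differ from $1$. They also help, since a pin occupies the place of a child and shifts the field. The loss and the gain occur in different branches of the recursion, but we can order the deletions so that they occur at the same vertices. Section~\ref{sec:scalar} quantifies the gain.

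Section~\ref{sec:contraction} contains the main estimate. We attach two numbers to each instance $I$. The number $M(I)$ measures the sensitivity of $\ell$ to distant data, normalized by the decay rate on the tree. The number $E(I)$ measures the largest imbalance among the other colors that can be produced by recoloring the pins of $I$. We prove by induction that
\[
M(I)^2+\tfrac19E(I)\leqslant1 .
\]
Thus an instance can be unbalanced only if it is correspondingly insensitive, and no contraction is lost. Section~\ref{sec:algorithms} derives the algorithms, and Section~\ref{sec:gibbs} treats the tree and the hard regime.

Several ingredients come from earlier work. Splitting a vertex into pinned copies goes back to Weitz~\cite{Wei} and, for many spins, to Gamarnik and Katz~\cite{GK}. The metric on $\ell$ is that of Li, Lu and Yin~\cite{LLY}. Its use together with a power mean over the children follows Sinclair, Srivastava, \v{S}tefankovi\v{c} and Yin~\cite{SSSY}. The critical case follows the method of~\cite{CCYZ}, and hardness is an application of~\cite{GSV15}. What is new is the comparison with the blurred value and the joint induction on $M$ and $E$.

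\section{The recursion on graphs}\label{sec:recursion}

We assume \eqref{eq:kappa} from now on. The letter $c$ ranges over $\{2,\ldots,q\}$, and $a$ ranges over $[q]$.

\subsection{Instances and their marginals}

A \emph{pin} has a label in $[q]\cup\{\circ\}$. The label $a$ stands for the point mass $\rho^a$ at $a$, and the blurred label $\circ$ stands for $\rho^\circ=(0,1/N,\ldots,1/N)$. A pin with vector $\rho$ at a vertex $u$ multiplies the weight of $\sigma$ by $1-\beta\rho_{\sigma_u}$.

An \emph{instance} consists of a finite simple graph with linearly ordered vertices, a root $v$, a list of pins at each vertex, and a set of vertices at which color $1$ is forbidden. At every vertex, the degree plus the number of pins must be at most $\Delta$. The instance is \emph{reduced} if this sum is at most $d$ at the root. It is \emph{blocked} if color $1$ is forbidden at the root, or if $p=0$ and the root has a pin labelled $1$.

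Conditioning on the color of a vertex amounts to deleting it and giving a pin to each neighbor. Hence all conditional measures of $\mu_G$ are described by instances. Every instance has positive partition function, since $N>\Delta$ when $p=0$.

\begin{lemma}\label{lem:apriori}
The root marginal $x$ of any instance satisfies
\[
x_c\leqslant\frac{1-x_1}{N-\beta\Delta},\qquad \frac{x_1}{1-x_1}\leqslant\frac{\lambda}{N-\beta\Delta}.
\]
Each nonzero $x_a$ is bounded below by a positive constant, and $x_1=0$ only for blocked instances. The constant depends only on $q,\Delta,p,\lambda$, locally uniformly in $\lambda$.
\end{lemma}

\begin{proof}
Given all other spins, color $a$ has weight $\lambda_at_a$ at the root, with $t_a\in[0,1]$. Each edge or pin lowers $\sum_ct_c$ by at most $\beta$, so $\sum_ct_c\geqslant N-\beta\Delta$. Averaging over the other spins gives the upper bounds.

If $p>0$, then $t_a\geqslant p^\Delta$ for every allowed color. If $p=0$, the conditional upper bounds also apply at each neighbor. Hence, with probability bounded below, no neighbor has color $a$. On this event $t_a\geqslant\gamma^\Delta$, unless $a$ is forbidden or is the label of a pin at the root.
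\end{proof}

\subsection{The one-step iteration}

Fix a label $\star\in\{1,\circ\}$, which we call \emph{heavy}. It will be chosen in Section~\ref{sec:scalar}. Let $u_1,u_2,\ldots$ be the neighbors of the root $v$ of an instance $I$, in increasing order. We obtain the reduced instance $I^{k,a}$ by deleting $v$, taking $u_k$ as the root, and adding one pin at each $u_j$ with $j\neq k$, as follows.
\begin{itemize}
\item For $a\geqslant2$, the label is $a$ if $j<k$, and $\circ$ if $j>k$.
\item For $a=1$, the label is $\star$ if $j<k$, and the other element of $\{1,\circ\}$ if $j>k$.
\end{itemize}
For a probability vector $x$ on $[q]$, put
\[
\varphi_a(x)=\frac{1-\beta x_a}{1-\beta(1-x_1)/N}.
\]

\begin{lemma}[One-step iteration]\label{lem:recursion}
Let $x^{k,a}$ be the root marginal of $I^{k,a}$. The root marginal of $I$ is
\begin{equation}\label{eq:recursion}
x_a=\frac{w_a}{\sum_{a'}w_{a'}},\qquad
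w_a=\lambda_a\prod_{\text{pins }\rho\text{ at }v}\varphi_a(\rho)\prod_k\varphi_a(x^{k,a}),
\end{equation}
except that $w_1=0$ if color $1$ is forbidden at $v$.
\end{lemma}

\begin{proof}
Let $Z(a)$ and $Z(\circ)$ be the partition functions obtained by deleting $v$ and giving every neighbor a pin labelled $a$ and $\circ$, respectively. For allowed colors, $x_a$ is proportional to $\lambda_aZ(a)\prod_\rho(1-\beta\rho_a)$.

Change the new pins from $\circ$ to $a$ one at a time. Use increasing order, unless $a=1$ and $\star=\circ$, in which case use decreasing order. When the pin at $u_k$ changes, the other pins are those of $I^{k,a}$. Adding a pin $\rho$ at the root of $I^{k,a}$ multiplies its partition function by $1-\beta\langle\rho,x^{k,a}\rangle$. This step therefore contributes $\varphi_a(x^{k,a})$, and so
\[
Z(a)/Z(\circ)=\prod_k\varphi_a(x^{k,a}).
\]
It remains to note that $Z(\circ)$ and the denominators of the $\varphi_a(\rho)$ do not depend on $a$.
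\end{proof}

\subsection{Logarithmic coordinates}

We describe a probability vector $x$ by
\[
\ell=\log\frac{x_1}{1-x_1},\qquad \xi_c=\frac{x_c}{1-x_1}.
\]
Define
\[
U(\ell)=\log\frac{e^\ell+\gamma}{\gamma(pe^\ell+1)},\qquad
L=\log\frac1{p\gamma},\qquad s=\log\frac{\lambda}{N\gamma^d}.
\]
The function $U$ increases from $U(-\infty)=0$ to $U(+\infty)=L$, where $L=\infty$ if $p=0$. A direct computation gives $\varphi_1(x)=\gamma^{-1}e^{-U(\ell)}$.

The root of a reduced instance has $d$ slots, which are filled by neighbors, filled by pins, or empty. Assign to each slot a number $z_j\in[0,L]$:
\begin{itemize}
\item $z_j=U(\ell_k)$ for the neighbor $u_k$, where $\ell_k$ is the log-odds of $x^{k,1}$;
\item $z_j=L$ for a pin labelled $1$, and $z_j=0$ for any other pin;
\item $z_j=\log(1/\gamma)$ for an empty slot.
\end{itemize}
Then \eqref{eq:recursion} becomes
\begin{equation}\label{eq:log}
\ell=s-\sum_{j=1}^dz_j-\log W,\qquad N\xi_c=\frac{w_c}{W},\qquad W:=\frac1N\sum_cw_c,
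\end{equation}
with $\ell=-\infty$ for a blocked instance.

\section{The scalar inequality}\label{sec:scalar}

This section concerns the two-spin map $T(\ell)=s-dU(\ell)$, which is $F$ in logarithmic coordinates. Its fixed point is $\ell_*=\log R_*$. With $R=e^\ell$, put
\[
h(\ell)=U'(\ell)=\frac{(1-p\gamma)R}{(pR+1)(R+\gamma)},\qquad g=\log h,
\]
so that $\theta=dh(\ell_*)$. Since $1-p\gamma=\beta(1+p/N)$, we have
\begin{equation}\label{eq:hbounds}
\beta x_1(1-x_1)\leqslant h(\ell)\leqslant\tfrac32\beta,\qquad h<1 .
\end{equation}
Differentiation gives
\begin{equation}\label{eq:gprime}
g'=1-\frac{pR}{pR+1}-\frac R{R+\gamma}=\frac{\gamma-pR^2}{(pR+1)(R+\gamma)},
\qquad
(g')^2=1-2\,\frac{1+p\gamma}{1-p\gamma}\,h+h^2 .
\end{equation}
Thus $g$ is strictly concave, $|g'|\leqslant1$, and $|g'|$ is a strictly decreasing function of $h$.

Define $H$ on $(0,L)$ by $H(U(\ell))=h(\ell)$. Then $H'(U(\ell))=g'(\ell)$, so $H$ is strictly concave. It extends continuously with $H(0)=0$, and with $H(L)=0$ if $p>0$. Set
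\[
\psi(t,z)=d^2H(z)\,h(s+t-dz),\qquad \Psi=\max_{0<z<L}\psi(0,z).
\]
The function $\log\psi$ is concave, and strictly so in $z$. Since $\psi(0,z)\to0$ at both ends of $(0,L)$, the maximum is attained at a unique point $\hat z=U(\hat\ell)$. Put $\ell'=T(\hat\ell)$. The tangent plane of $\log\psi$ at $(0,\hat z)$ gives
\begin{equation}\label{eq:tangent}
\psi(t,z)\leqslant\Psi\,e^{g'(\ell')t}\qquad\text{for all }t\text{ and }z.
\end{equation}

The next lemma is essentially the contraction estimate of~\cite{LLY}. We include a proof because we also need its statements about $\ell'$.

\begin{lemma}\label{lem:scalar}
If $\theta<1$, then $\Psi<1$ and $h(\ell')<1/d$. If $\theta=1$, then $\Psi=1$ and $\ell'=\ell_*$. If $\theta>1$, then $\Psi>1$.
\end{lemma}

\begin{proof}
The condition for a maximum is $g'(\hat\ell)=dh(\hat\ell)\,g'(\ell')$. Suppose first that $dh(\hat\ell)\geqslant1$. Then $|g'(\hat\ell)|\geqslant|g'(\ell')|$, and hence $h(\ell')\geqslant h(\hat\ell)\geqslant1/d$. As $\ell_*$ lies between $\hat\ell$ and $\ell'$, concavity of $g$ gives $\theta\geqslant1$.

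Consequently, $\theta<1$ forces $dh(\hat\ell)<1$. The same comparison then gives $h(\ell')\leqslant h(\hat\ell)<1/d$, and $\Psi=d^2h(\hat\ell)h(\ell')<1$.

For the other two claims, note that $\psi(0,U(\ell_*))=\theta^2$, and that $\ell_*$ satisfies the condition for a maximum when $\theta=1$.
\end{proof}

We now choose the heavy label: $\star=1$ if $g'(\ell')\geqslant0$, and $\star=\circ$ otherwise. For $p=0$ we always have $\star=1$.

\begin{lemma}[Gain from heavy pins]\label{lem:gain}
Assume $\theta<1$. Consider \eqref{eq:log} at a root that is not blocked and has $n_\star$ heavy pins. Allow arbitrary values $\ell_k\in[-\infty,\infty)$ and $W>0$, and put $\zeta=\min\{1,\beta n_\star\}$. Then
\[
d\,h(\ell)\sum_kh(\ell_k)\leqslant\Psi\max\{W,W^{-1}\}\cdot
\begin{cases}1-\zeta/3,&\beta d\geqslant6,\\ 1,&\beta d<6.\end{cases}
\]
\end{lemma}

\begin{proof}
In every slot holding a heavy pin, move $z_j$ to the opposite end of $[0,L]$. If $p=0$, there is no such slot, as the root is not blocked. Let $\bar z$ be the mean of the $d$ resulting numbers. Then $\ell=s+t-d\bar z$, where
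\[
t=-\log W-n_\star L\quad\text{if }\star=1,\qquad
t=-\log W+n_\star L\quad\text{if }\star=\circ.
\]
Since $H$ is nonnegative and concave, $\sum_kh(\ell_k)\leqslant dH(\bar z)$. By \eqref{eq:tangent} and $L\geqslant\beta$, the quantity to be bounded is at most
\[
\psi(t,\bar z)\leqslant\Psi\exp\bigl(|\log W|-|g'(\ell')|\,\beta n_\star\bigr).
\]
If $\beta d\geqslant6$, then \eqref{eq:gprime} and Lemma~\ref{lem:scalar} give $g'(\ell')^2\geqslant1-4/(\beta d)>1/4$. Finally, $e^{-\beta n_\star/2}\leqslant1-\zeta/3$.
\end{proof}

\begin{lemma}[Points of period two]\label{lem:periodic}
Let $D(\ell)=\ell-T(T(\ell))$. If $\theta\leqslant1$, then $D$ is strictly increasing. If $\theta>1$, then $D$ has exactly three zeros $\ell_-<\ell_*<\ell_+$. In this case $T$ exchanges $\ell_-$ and $\ell_+$, and $d^2h(\ell_-)h(\ell_+)<1$.
\end{lemma}

\begin{proof}
We have $D'(\ell)=1-\psi(0,U(\ell))$, and $D(\ell)\to\pm\infty$ as $\ell\to\pm\infty$. If $\theta\leqslant1$, then $D'>0$ except possibly at one point. If $\theta>1$, strict log-concavity shows that $D'$ is negative on a bounded open interval containing $\ell_*$ and positive outside its closure. Hence $D$ has exactly one zero on each side of this interval, and $D'>0$ at both. The decreasing map $T$ permutes the zeros of $D$, so it exchanges these two.
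\end{proof}

\section{Compensation and contraction}\label{sec:contraction}

Throughout this section, assume $\theta<1$ and put
\[
\Theta=\max\{\sqrt\Psi,\,0.99\}<1 .
\]

\subsection{The truncated recursion}

A \emph{state} is a probability vector $x$ together with a tangent vector at $x$, which we indicate by a dot. We measure it by
\[
e_c=|N\xi_c-1|,\qquad m=\sqrt{h(\ell)}\,|\dot\ell|,\qquad \tau_c=\sqrt\beta\,N|\dot\xi_c| .
\]
At a blocked instance we require $x_1=\dot x_1=0$ and set $m=0$. At any other instance we require $0<x_1<1$. By \eqref{eq:hbounds},
\begin{equation}\label{eq:xdot}
\sqrt\beta\,|\dot x_1|=\sqrt\beta\,x_1(1-x_1)|\dot\ell|\leqslant m/2 .
\end{equation}

Unfolding \eqref{eq:recursion} $r$ times produces a tree of instances. An \emph{evaluation of depth $r$} assigns to each node at depth $r$ an arbitrary state with
\begin{equation}\label{eq:leaf}
e_c\leqslant1,\qquad m\leqslant\tfrac12,\qquad\tau_c\leqslant1\qquad\text{for all }c.
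\end{equation}
It then propagates the states to the root by \eqref{eq:recursion} and the chain rule. Different nodes may receive unrelated states.

We must compare instances that differ in the labels of their pins. Write $J\preceq I$ if $J$ arises from $I$ by relabelling pins in such a way that every pin labelled $c\geqslant2$ in $J$ is labelled $c$ or $\star$ in $I$. Clearly $I\preceq I$. The orders in Section~\ref{sec:recursion} were chosen so that
\begin{equation}\label{eq:shadow}
J\preceq I\quad\Longrightarrow\quad J^{k,c}\preceq I^{k,1}\qquad\text{for all }k\text{ and }c.
\end{equation}
Indeed, the new pins labelled $c$ in $J^{k,c}$ sit at the vertices $u_j$ with $j<k$. The new pins of $I^{k,1}$ at these vertices are heavy.

For a reduced instance $I$, define
\[
M_r(I)=\sup\frac m{\Theta^r},\qquad
E_{r,c}(I)=\sup_{J\preceq I}\,\sup\left(e_c+\frac{\tau_c}{\Theta^r}\right),\qquad
E_r(I)=\frac1N\sum_cE_{r,c}(I).
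\]
The unlabelled suprema run over the root states of all evaluations of depth $r$, of $I$ in the first formula and of $J$ in the second.

\begin{theorem}[Contraction at the tree rate]\label{thm:contraction}
For every $r\geqslant0$ and every reduced instance $I$, each evaluation of depth $r$ gives $e_c\leqslant1$ for all $c$ at the root, and
\begin{equation}\label{eq:main}
M_r(I)^2+\tfrac19E_r(I)\leqslant1 .
\end{equation}
\end{theorem}

We prove this by induction on $r$. For $r=0$, the left side of \eqref{eq:main} is at most $1/4+2/9$. For the rest of the section, let $r\geqslant1$ and assume the theorem at depth $r-1$ for all reduced instances.

Fix $I$. Suppose that its root has $n$ pins, of which $n_c$ are labelled $c$ and $n_\star$ are heavy. Put
\[
\nu=\frac nd,\qquad\zeta=\min\{1,\beta n_\star\},\qquad
A_c=\frac1d\sum_kE_{r-1,c}(I^{k,1}),\qquad A=\frac1N\sum_cA_c .
\]
The root has at most $d-n$ neighbors, so the induction hypothesis gives
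\begin{equation}\label{eq:IH}
\frac1d\sum_kM_{r-1}(I^{k,1})^2\leqslant1-\nu-\frac A9,\qquad A\leqslant9 .
\end{equation}

\subsection{The remaining colors}

\begin{lemma}[Imbalance]\label{lem:imbalance}
For every $J\preceq I$, each evaluation of $J$ of depth $r$ satisfies $e_c\leqslant1$ for all $c$, and
\begin{equation}\label{eq:W}
|W-1|\leqslant2.01\,\kappa\min\{1,\nu+A\},\qquad
\sqrt\beta\,\frac{|\dot W|}W\leqslant1.1\,\kappa A\,\Theta^r .
\end{equation}
Moreover,
\begin{equation}\label{eq:E}
E_r(I)\leqslant1.1\,\zeta+5\kappa\nu+6\kappa A .
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1: the values.}
Let $n_c'$ be the number of pins labelled $c$ at the root of $J$, and put $n'=\sum_cn'_c\leqslant n$. By \eqref{eq:recursion},
\[
w_c=p^{n_c'}\omega_c,\qquad \omega_c:=\gamma^{-n'}\prod_k\varphi_c(x^{k,c}),
\]
where $x^{k,c}$ now denotes the vector computed at $J^{k,c}$.

Set $b=\beta/(N-\beta)$. Then $\gamma^{-1}=1+b$, and $b\leqslant\kappa/d$ because $\beta\Delta\leqslant N$. With $y=1-x_1$,
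\[
\varphi_c(x)=\frac{1-\beta y\xi_c}{1-\beta y/N},\qquad\text{so that}\qquad|\varphi_c(x)-1|\leqslant b\,e_c .
\]
By \eqref{eq:shadow}, the values of $e_c$ at the instances $J^{k,c}$ sum to at most $dA_c$, and by induction each is at most $1$. Thus $\omega_c$ is a product of at most $d$ factors whose distances from $1$ sum to at most $\kappa\min\{1,\nu+A_c\}$. Since $e^t-1\leqslant1.01t$ on $[0,0.01]$,
\[
|w_c-1|\leqslant(1-p^{n'_c})+1.01\,\kappa\min\{1,\nu+A_c\},\qquad w_c\leqslant1+1.01\kappa .
\]
The average of $1-p^{n'_c}$ over $c$ is at most $\beta n/N\leqslant\kappa\nu$. This proves the first bound in \eqref{eq:W}. It follows that
\[
W^{-1}\leqslant1.03,\qquad N\xi_c=w_c/W\leqslant1.04,
\]
and in particular $e_c\leqslant1$.

Since $J\preceq I$, we have $n'_c\leqslant n_c+n_\star$, and therefore $1-p^{n'_c}\leqslant\beta n_c+\zeta$. Using $e_c\leqslant(|w_c-1|+|W-1|)/W$, we obtain
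\begin{equation}\label{eq:ec}
e_c\leqslant1.03\bigl[\zeta+\beta n_c+1.01\kappa(\nu+A_c)+2.01\kappa(\nu+A)\bigr].
\end{equation}

\emph{Step 2: the derivatives.}
At any state with $e_c\leqslant1$,
\[
\frac{\dot\varphi_c}{\varphi_c}
=-\frac{\beta y\,\dot\xi_c}{1-\beta y\xi_c}
-\frac{\beta(\xi_c-1/N)\,\dot y}{(1-\beta y\xi_c)(1-\beta y/N)} .
\]
Both denominators are at least $1-3\beta/N\geqslant0.99$, and $\beta/N\leqslant\kappa/d$. Together with \eqref{eq:xdot}, this gives
\[
\sqrt\beta\,\frac{|\dot\varphi_c|}{\varphi_c}\leqslant\frac{1.02\,\kappa}d\,(\tau_c+e_cm).
\]
At $J^{k,c}$, the induction hypothesis gives $m\leqslant\Theta^{r-1}$. By \eqref{eq:shadow}, the state there satisfies
\[
\tau_c+e_cm\leqslant\Theta^{r-1}E_{r-1,c}(I^{k,1}).
\]
Summing over $k$ and using $\Theta\geqslant0.99$, we find
\[
\sqrt\beta\,\frac{|\dot\omega_c|}{\omega_c}\leqslant1.04\,\kappa A_c\,\Theta^r .
\]
The second bound in \eqref{eq:W} follows, since $\dot W/W$ is the average over $c$ of $(w_c/W)\,\dot\omega_c/\omega_c$. At the root we also get
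\begin{equation}\label{eq:tauc}
\tau_c=\sqrt\beta\,\frac{w_c}W\left|\frac{\dot\omega_c}{\omega_c}-\frac{\dot W}W\right|
\leqslant1.04\,\kappa\,(1.04A_c+1.1A)\,\Theta^r .
\end{equation}

\emph{Step 3: averaging over the colors.}
The right sides of \eqref{eq:ec} and \eqref{eq:tauc} depend on $I$ and $c$, but not on $J$ or on the evaluation. They therefore bound the suprema defining $E_{r,c}(I)$. Averaging over $c$, with $N^{-1}\sum_c\beta n_c\leqslant\kappa\nu$, yields
\[
E_r(I)\leqslant1.03\,\zeta+4.15\,\kappa\nu+5.35\,\kappa A,
\]
which implies \eqref{eq:E}.
\end{proof}

In \eqref{eq:E} the pins labelled $c$ enter only through their average over the colors, and this is the source of the factor $\kappa$ in front of $\nu$. The heavy pins have no such factor, because all of them may be given the same color. Lemma~\ref{lem:gain} is what pays for them.

\subsection{The first color}

\begin{lemma}[Sensitivity]\label{lem:sensitivity}
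If $I$ is not blocked, then
\[
M_r(I)^2\leqslant1-\frac\zeta8-\frac\nu4-\frac{2A}{27}+2.1\,\kappa\nu+5.2\,\kappa A .
\]
\end{lemma}

\begin{proof}
Fix an evaluation, and let $m_k$ be the value of $m$ at $I^{k,1}$. Differentiating \eqref{eq:log} gives
\[
\dot\ell=-\sum_kh(\ell_k)\dot\ell_k-\dot W/W,
\]
where blocked children contribute nothing. By the Cauchy--Schwarz inequality, \eqref{eq:hbounds} and \eqref{eq:W},
\begin{equation}\label{eq:CS}
m\leqslant\Bigl(d\,h(\ell)\sum_kh(\ell_k)\Bigr)^{1/2}\Bigl(\frac1d\sum_km_k^2\Bigr)^{1/2}+1.4\,\kappa A\,\Theta^r .
\end{equation}
Define
\[
X=\Bigl(1-\nu-\frac A9\Bigr)\cdot\begin{cases}1-\zeta/3,&\beta d\geqslant6,\\1,&\beta d<6,\end{cases}
\qquad Y=\max\{W,W^{-1}\}.
\]
We have $0\leqslant X\leqslant1$ by \eqref{eq:IH}, and $Y\leqslant1+2.1\kappa\min\{1,\nu+A\}$ by \eqref{eq:W}. Insert Lemma~\ref{lem:gain} and \eqref{eq:IH} into \eqref{eq:CS}. Since $\Psi\leqslant\Theta^2$, we obtain
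\[
m/\Theta^r\leqslant\sqrt{XY}+1.4\,\kappa A .
\]
Now square, using $\sqrt{XY}\leqslant1.02$ and $\kappa A\leqslant0.09$. This gives
\[
(m/\Theta^r)^2\leqslant X+2.1\kappa(\nu+A)+2.86\,\kappa A+0.18\,\kappa A .
\]

It remains to bound $X$. If $\beta d\geqslant6$, then $X\leqslant1-\zeta/3-\frac23(\nu+A/9)$. If $\beta d<6$, then $\zeta\leqslant\beta n\leqslant6\nu$, and so $\nu\geqslant\nu/4+\zeta/8$. In both cases
\[
X\leqslant1-\frac\zeta8-\frac\nu4-\frac{2A}{27}. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:contraction}]
The bound $e_c\leqslant1$ is part of Lemma~\ref{lem:imbalance}. If $I$ is blocked, then $M_r(I)=0$, and \eqref{eq:E} gives $E_r(I)\leqslant2$. Otherwise, Lemmas~\ref{lem:imbalance} and~\ref{lem:sensitivity} give
\[
M_r(I)^2+\frac{E_r(I)}9\leqslant
1-\Bigl(\frac18-\frac{1.1}9\Bigr)\zeta
-\Bigl(\frac14-2.1\kappa-\frac{5\kappa}9\Bigr)\nu
-\Bigl(\frac2{27}-5.2\kappa-\frac{6\kappa}9\Bigr)A .
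\]
All three brackets are positive when $\kappa\leqslant1/100$. This completes the induction.
\end{proof}

\section{From contraction to counting and sampling}\label{sec:algorithms}

In this section $K$ denotes constants depending only on $q,\Delta,p,\lambda$, and locally uniformly on $\lambda$. The dependence on $1-\Theta$ is always displayed.

\subsection{Strong spatial mixing and deterministic counting}

By Lemma~\ref{lem:apriori}, there is a compact interval that contains the log-odds of every instance that is not blocked. Call a vector \emph{admissible} for an instance if $e_c\leqslant1$ for all $c$ and its log-odds lies in this interval, or equals $-\infty$ when the instance is blocked. True marginals are admissible.

\begin{proposition}\label{prop:decay}
Assume $\theta<1$, and let $I$ be any instance with root $v$.
\begin{enumerate}
\item[(a)] Any two choices of admissible vectors at depth $r$ of the recursion give root vectors that differ by at most $K\Theta^r$.
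\item[(b)] For every $a\in[q]$,
\[
\sum_u\sum_{a'\in[q]}\bigl|\Cov(\one_{\{\sigma_v=a\}},\one_{\{\sigma_u=a'\}})\bigr|\leqslant\frac K{1-\Theta}.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Suppose first that $I$ is reduced. Theorem~\ref{thm:contraction} gives $m\leqslant\Theta^r$ and $\tau_c\leqslant9N\Theta^r$ at the root. By \eqref{eq:xdot} and linearity in the tangent vectors, bounded values of $m$ and $\tau_c$ at depth $r$ produce $\|\dot x\|_\infty\leqslant K\Theta^r$ at the root. For general $I$, apply this to the instances $I^{k,a}$, which are reduced. The last step of \eqref{eq:recursion} has bounded derivatives, since its denominator is at least $N/2$.

For (a), interpolate linearly in the coordinates $(\ell,\xi)$ at depth $r$ and integrate.

For (b), multiply the weight of color $a'$ at each vertex $u$ by $e^{t\phi_u(a')}$, where $|\phi|\leqslant1$. The recursion remains valid, with this extra factor in $w_{a'}$ at each node whose root is $u$. Unfold it completely and differentiate at $t=0$. The factor at a node contributes a tangent vector with $m\leqslant2$ and $\tau_c\leqslant4$ at that node. By the chain rule, the nodes at depth $r$ together contribute at most $K\Theta^r$ to the derivative of $x_a$. This derivative equals
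\[
\sum_{u,a'}\phi_u(a')\Cov(\one_{\{\sigma_v=a\}},\one_{\{\sigma_u=a'\}}).
\]
Sum over $r$ and choose the signs $\phi_u(a')$ to match the covariances.
\end{proof}

Two boundary conditions on the same set that agree within distance $r+1$ of $v$ give the same recursion down to depth $r$, with the same blocked nodes. Part (a) therefore implies strong spatial mixing.

The recursion has at most $(q\Delta)^r$ nodes at depth $r$. Taking $r=O(\log(|V|/\varepsilon))$, we can compute any conditional marginal to additive error $\varepsilon/(4q|V|)$ in polynomial time. Now color the vertices one at a time, always choosing a color of largest estimated conditional probability. Each chosen color has probability at least $1/(2q)$. The weight of the resulting configuration, divided by the product of the estimates, approximates $Z_G$ within a factor $e^{\pm\varepsilon}$. This gives the FPTAS.

\subsection{The Glauber dynamics}

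The Glauber dynamics resamples the spin at a uniformly chosen vertex from its conditional law. For a measure $\mu$, write
\[
\mathcal E_\mu(f)=\sum_v\E\Var_\mu\bigl(f\mid(\sigma_u)_{u\neq v}\bigr).
\]
We use the following theorem of Chen, Liu and Vigoda~\cite{CLV}; see also~\cite{BCCPSV} for general spin systems. Consider a spin system on a graph of bounded degree, and suppose that under every feasible conditioning
\begin{itemize}
\item the Glauber dynamics is irreducible,
\item all nonzero marginals are bounded below, and
\item the largest eigenvalue of the matrix with entries $\mu[\sigma_u=a'\mid\sigma_v=a]-\mu[\sigma_u=a']$ for $u\neq v$, and $0$ for $u=v$, is bounded above.
\end{itemize}
Then $\Var_\mu f\leqslant C\mathcal E_\mu(f)$ for all $f$, and the mixing time is at most $C|V|\log|V|$ for $|V|\geqslant2$. Here $C$ depends only on the degree and on the two bounds.

All three conditions hold for every instance when $\theta<1$. Irreducibility is clear for $p>0$. For $p=0$ it holds because the number of allowed colors at each vertex exceeds its degree by at least two. The second condition is Lemma~\ref{lem:apriori}. Together with Proposition~\ref{prop:decay}(b), that lemma also bounds the absolute row sums of the matrix, which gives the third.

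\subsection{The critical field}

\begin{proposition}\label{prop:critical}
If $\theta=1$ and $pR_*^2\neq\gamma$, then the Glauber dynamics of every instance mixes in polynomial time.
\end{proposition}

\begin{proof}
We use the localization underlying the field dynamics~\cite{CFYZ,CE}, in the manner of~\cite{CCYZ}. By \eqref{eq:gprime}, $g'(\ell_*)\neq0$. Let $B_v$ be the event $\{\sigma_v=1\}$ if $g'(\ell_*)>0$, and the event $\{\sigma_v\neq1\}$ otherwise.

Sample $\sigma$ from the measure $\mu$ of the instance, and give each vertex an independent exponential clock of rate one. When the clock at $v$ rings, announce $v$ if $B_v$ holds. Let $\mu_t$ be the law of $\sigma$ given the announcements up to time $t$. In the first case, $\mu_t$ is the model with field $\lambda e^{-t}$ in which the announced vertices have color $1$. In the second case, it is the model with field $\lambda e^t$ in which color $1$ is forbidden at the announced vertices.

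By \eqref{eq:tangent} and Lemma~\ref{lem:scalar}, the value of $\Psi$ for the new field is at most $e^{-|g'(\ell_*)|t}$. Hence the new field has $\theta<1$, and $1-\Theta\geqslant t/K$ for $0<t\leqslant1$. Proposition~\ref{prop:decay}(b) and Lemma~\ref{lem:apriori} now give
\[
\max_{v:\,\mu_t[B_v]>0}\ \sum_u\frac{|\Cov_{\mu_t}(\one_{B_v},\one_{B_u})|}{\mu_t[B_v]}\leqslant C(t):=\min\{|V|,K/t\}.
\]
The row sums bound the largest eigenvalue of the normalized covariance matrix. By duality, every function $f$ satisfies
\[
\sum_{v:\,\mu_t[B_v]>0}\frac{\Cov_{\mu_t}(f,\one_{B_v})^2}{\mu_t[B_v]}\leqslant C(t)\Var_{\mu_t}f .
\]

A vertex $v$ that has not yet been announced is announced at rate $\mu_t[B_v]$. When this happens, the martingale $\E_{\mu_t}f$ jumps by $\Cov_{\mu_t}(f,\one_{B_v})/\mu_t[B_v]$. Therefore
\[
\frac{\mathrm d}{\mathrm dt}\E\Var_{\mu_t}f\geqslant-C(t)\,\E\Var_{\mu_t}f,
\qquad\text{and so}\qquad
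\Var_\mu f\leqslant K|V|^K\,\E\Var_{\mu_1}f .
\]
The measure $\mu_1$ is subcritical, so $\Var_{\mu_1}f\leqslant C\mathcal E_{\mu_1}(f)$ with a constant independent of the announcements. The law of total variance gives $\E\,\mathcal E_{\mu_1}(f)\leqslant\mathcal E_\mu(f)$. Thus the spectral gap is bounded below by an inverse polynomial in $|V|$. Since every feasible configuration has probability at least $e^{-K|V|}$, the mixing time is polynomial.
\end{proof}

The proposition applies to all conditional measures. The standard reduction from counting to sampling~\cite{JVV} therefore gives an FPRAS.

\section{Gibbs uniqueness and the complementary parameter range}\label{sec:gibbs}

\subsection{Uniqueness on the tree}

On a tree, the marginal $x$ at the root of a subtree is obtained from those of its $d$ child subtrees by
\begin{equation}\label{eq:tree}
x_a\propto\lambda_a\prod_{k=1}^d(1-\beta x^{k}_a).
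\end{equation}
Put $\operatorname{osc}(x)=\max_{c,c'}\log(x_c/x_{c'})$. Suppose that $0<x^k_c\leqslant2/N$ for all $k$ and $c$. Then
\[
\left|\log\frac{1-\beta x^k_c}{1-\beta x^k_{c'}}\right|
\leqslant\frac{\beta|x^k_c-x^k_{c'}|}{1-2\beta/N}
\leqslant\frac{3\beta}N\operatorname{osc}(x^k),
\]
and consequently
\begin{equation}\label{eq:osc}
\operatorname{osc}(x)\leqslant3\kappa\max_k\operatorname{osc}(x^k).
\end{equation}

\begin{proposition}\label{prop:tree}
The Gibbs measure on the $\Delta$-regular tree is unique if and only if $\theta\leqslant1$.
\end{proposition}

\begin{proof}
Assume $\theta\leqslant1$, and consider $d$-ary trees of increasing height with arbitrary boundary conditions. By Lemma~\ref{lem:apriori}, at height two or more both $\ell$ and $\operatorname{osc}(x)$ are uniformly bounded, and $x_c\leqslant2/N$. Hence \eqref{eq:osc} shows that $\xi$ tends uniformly to the uniform vector. It follows that $W\to1$ in \eqref{eq:log}.

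Let $\overline\ell$ be the upper limit of the largest possible log-odds at the root, and let $\underline\ell$ be the lower limit of the smallest. Then \eqref{eq:log} gives $\overline\ell\leqslant T(\underline\ell)$ and $\underline\ell\geqslant T(\overline\ell)$. Thus $D(\overline\ell)\leqslant0\leqslant D(\underline\ell)$, and Lemma~\ref{lem:periodic} forces $\overline\ell=\underline\ell=\ell_*$.

The law of the spins in a finite ball is a continuous function of the marginals of the subtrees attached to it. It therefore has a limit independent of the boundary condition, and the Gibbs measure is unique.

If $\theta>1$, let $x^\pm$ be the vectors with log-odds $\ell_\pm$ and uniform $\xi$. The recursion \eqref{eq:tree} exchanges them. Placing them on the two parity classes, in either order, defines two distinct Gibbs measures.
\end{proof}

\subsection{Hardness outside the uniqueness region}

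We recall what we need from Galanis, \v{S}tefankovi\v{c} and Vigoda~\cite[Theorems~1.2, 1.5 and~4.1]{GSV15}. Let $B$ be a symmetric, nonnegative, irreducible and aperiodic $q\times q$ matrix with one positive and $q-1$ negative eigenvalues. The \emph{dominant phases} of the spin system with interaction matrix $B$ correspond to the maximizers, up to scaling, of
\[
\Phi(\mathbf r,\mathbf c)=\frac{\mathbf r^{\mathsf T}B\mathbf c}{\|\mathbf r\|_{\Delta/d}\,\|\mathbf c\|_{\Delta/d}}
\]
over nonnegative vectors. Every maximizer satisfies
\begin{equation}\label{eq:fixed}
\mathbf r_a\propto(B\mathbf c)_a^d,\qquad\mathbf c_a\propto(B\mathbf r)_a^d .
\end{equation}
A dominant phase is \emph{Hessian dominant} if the Jacobian of the two-step recursion at this fixed point has spectral radius less than one. It is \emph{translation invariant} if $\mathbf r\propto\mathbf c$.

Suppose that all dominant phases are Hessian dominant and that none is translation invariant. Suppose also that they are obtained from one another by exchanging $\mathbf r$ and $\mathbf c$ and applying permutations that preserve $B$. Then the partition function has no FPRAS on triangle-free $\Delta$-regular graphs, unless $\mathrm{NP}=\mathrm{RP}$.

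\begin{proposition}\label{prop:hard}
If $\theta>1$, then $Z_G$ has no FPRAS on triangle-free $\Delta$-regular graphs, unless $\mathrm{NP}=\mathrm{RP}$.
\end{proposition}

\begin{proof}
Take $B_{aa'}=(\lambda_a\lambda_{a'})^{1/\Delta}(1-\beta\delta_{a,a'})$. On $\Delta$-regular graphs its partition function is $Z_G$. It is irreducible and aperiodic because $q\geqslant3$. It is congruent to a matrix with eigenvalues $q-\beta,-\beta,\ldots,-\beta$, so it has the required signature.

\emph{Step 1: the fixed points.}
Under the substitution $x_a\propto\lambda_a^{1/\Delta}\mathbf r_a$, $x'_a\propto\lambda_a^{1/\Delta}\mathbf c_a$, the equations \eqref{eq:fixed} say that \eqref{eq:tree}, with equal children, exchanges $x$ and $x'$. Since $\sum_c(1-\beta x'_c)^d\geqslant N-\beta d$, we have $0<x_c\leqslant2/N$, and likewise for $x'$. Applying \eqref{eq:osc} twice gives $\operatorname{osc}(x)=\operatorname{osc}(x')=0$. By Lemma~\ref{lem:periodic}, there are exactly three fixed points. They are $(x^+,x^-)$, $(x^-,x^+)$, and a translation invariant one with log-odds $\ell_*$.

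\emph{Step 2: the translation invariant point is not dominant.}
Let $(\mathbf r,\mathbf r)$ be this point. Let the pair $(a,a')$ have law proportional to $\mathbf r_aB_{aa'}\mathbf r_{a'}$. By \eqref{eq:fixed}, both marginals are proportional to $\mathbf r_a^{\Delta/d}$.

Let $f$ be the indicator of color $1$ minus its mean under this marginal, and let $\mathsf v>0$ be its variance. The probability that $a'=1$ is $pR_*/(pR_*+1)$ given $a=1$, and $R_*/(R_*+\gamma)$ given $a\neq1$. The difference is $-h(\ell_*)$, so $\E f(a)f(a')=-h(\ell_*)\mathsf v$. Expanding the numerator and the two norms gives
\[
\frac{\Phi\bigl(\mathbf r(1+\varepsilon f),\mathbf r(1-\varepsilon f)\bigr)}{\Phi(\mathbf r,\mathbf r)}
=1+\varepsilon^2\,\mathsf v\Bigl(h(\ell_*)-\frac1d\Bigr)+O(\varepsilon^3),
\]
where the products of vectors are coordinatewise. This exceeds $1$ for small $\varepsilon\neq0$, because $\theta>1$. As $\Phi$ is symmetric, the dominant phases are exactly the other two fixed points.

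\emph{Step 3: stability.}
By symmetry among the colors $2,\ldots,q$, the Jacobian of the two-step recursion at $x^\pm$ preserves the direction of $\ell$ and the space of perturbations of $\xi$. On the first its eigenvalue is $d^2h(\ell_-)h(\ell_+)$, which is less than one by Lemma~\ref{lem:periodic}. On the second its spectral radius is at most $(3\kappa)^2<1$, by \eqref{eq:osc}. Both dominant phases are therefore Hessian dominant. They differ by the exchange of $\mathbf r$ and $\mathbf c$, so the quoted theorem applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:colorings}]
The statement about the tree is Proposition~\ref{prop:tree}. Part (i) was deduced from Proposition~\ref{prop:decay} in Section~\ref{sec:algorithms}. Parts (ii) and (iii) follow from Propositions~\ref{prop:critical} and~\ref{prop:hard}.

For $p=0$, we have $\theta=dR_*/(R_*+\gamma)$ and $\lambda=NR_*(R_*+\gamma)^d$. Both increase with $R_*$, and $\theta=1$ exactly when $R_*=\gamma/(d-1)$. Substituting this value gives the bound in the corollary.
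\end{proof}

\end{document}
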